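\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{Def}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\T}{\mathsf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vpt}{\widetilde\varphi}
\newcommand{\rt}{\widetilde r}
\newcommand{\qt}{\widetilde q}
\newcommand{\gt}{\widetilde g}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\fa}{\mathfrak a}
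\newcommand{\fc}{\mathfrak c}
\newcommand{\fw}{\mathfrak w}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title[Bulk universality with a sparse variance profile]{Non-Hermitian random matrices with a sparse variance profile: universality in the bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $n$, let $Y_n$ be an $n\times n$ matrix with independent centered complex entries, and let $V_n$ be the matrix of their variances. Cook, Hachem, Najim and Renfrew described the global spectrum of $Y_n$ by a radial density $f_n$, obtained from a system of Master Equations. We determine the spectrum at the scale of the eigenvalue spacing.

Assume that the walk with weights $V_n$ mixes in a bounded number of steps. We prove that around any point $z\neq0$ of the bulk, the eigenvalues, magnified by $\sqrt{\pi nf_n(z)}$, converge in distribution to the Ginibre point process. The support of $V_n$ is deterministic and may have only $n^{\eps}$ entries per row, and the entries may be discrete. The theorem covers arbitrary comparable weights on any expander of polynomial degree, as well as all bounded robustly irreducible dense profiles.
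\end{abstract}

\maketitle

\section{Introduction}

Consider an $n\times n$ matrix with i.i.d.\ centered entries of variance $1/n$. By the circular law its eigenvalues fill the unit disk, so neighboring eigenvalues are about $n^{-1/2}$ apart. For complex Gaussian entries, Ginibre \cite{Gin} computed what is seen at this scale. After multiplication by $\sqrt n$, the eigenvalues converge to the determinantal process on $\C$ with kernel
\[
\pi^{-1}\exp\big(\zeta\bar\omega-|\zeta|^2/2-|\omega|^2/2\big),
\]
called the \emph{Ginibre process}. \emph{Bulk universality} is the assertion that the same process appears for other matrices.

Tao and Vu \cite{TV2} proved this when four moments of the entries are Gaussian. The matching condition was removed by Maltsev and Osman \cite{MO} for complex entries, and by Dubova and Yang \cite{DY} and Osman \cite{O1} for real entries. Osman \cite{O2} then treated randomly sparsified complex matrices with $n^\eps$ nonzero entries per row. In all these works the entries have the same variance. Deformed Ginibre matrices are studied in \cite{ASS}, and Han \cite{Han} recently obtained Ginibre statistics for Gaussian block band matrices of bandwidth much larger than $\sqrt n$.

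Models of neural networks and food webs call for variances that are prescribed, unequal and often zero. Cook, Hachem, Najim and Renfrew \cite{CHNR1,CHNR2} found the global law for dense profiles of this kind and studied its density. Alt, Erd\H os and Kr\"uger \cite{AEK} proved a local law when all variances are of order $1/n$. Han and Song \cite{HS} extended the global law to sparse profiles, under an anti-concentration condition on the entries. In this article we prove bulk universality for a class of profiles that contains both dense and very sparse ones.

\subsection{The model}

\begin{Def}\label{def:model}
A \emph{complex random matrix with variance profile} $V=V_n$ is an $n\times n$ matrix $Y=Y_n$ with independent entries such that
\[
\E Y_{ij}=\E Y_{ij}^2=0,\qquad \E|Y_{ij}|^2=V_{ij}.
\]
\end{Def}

The basic example is $Y_{ij}=\sqrt{V_{ij}}X_{ij}$ with i.i.d.\ $X_{ij}$, for instance with independent Bernoulli real and imaginary parts.

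\subsection{Master equations and deterministic equivalents}

For $s>0$ and $\eta\ge0$, the equations of \cite{CHNR1,CHNR2} for two vectors $r,\rt$ are
\begin{equation}\label{ME}
r_i=\frac{\vpt_i}{d_i},\quad \rt_i=\frac{\vp_i}{d_i},\qquad\text{where}\quad \vp=\eta+V\rt,\quad \vpt=\eta+V^\T r,\quad d_i=s^2+\vp_i\vpt_i .
\end{equation}
Let $q(s),\qt(s)$ be the limit of the positive solution as $\eta\downarrow0$. The \emph{deterministic equivalent} of the spectrum is the radial measure that gives mass $F_n(s)=1-n^{-1}q^\T V\qt$ to the disk of radius $s$. Its density is
\[
f_n(z)=\frac1\pi\,\frac{dF_n}{d(s^2)}\Big|_{s=|z|},\qquad 0<|z|<\sqrt{\rho(V)},
\]
where $\rho(V)$ is the spectral radius.

\subsection{Contributions of this paper}

Theorem \ref{th:main} shows that, when $V$ mixes in a bounded number of steps, the local spectrum depends on $V$ and on the entry laws only through the number $f_n(z)$. We are not aware of an earlier bulk universality theorem in the literature for non-Hermitian matrices on a prescribed support of degree below $\sqrt n$.

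The usual proof of universality begins by splitting off a small i.i.d.\ Gaussian matrix from $Y$. This is impossible when variances vanish, and here all but $n^{1+\eps}$ of them may vanish. We show that part of the variance of $Y$ can nevertheless be traded for such a component, of variance slightly above $n^{-2}$ per entry.

Section \ref{sec:results} contains the statements and examples. In Section \ref{sec:local} we study \eqref{ME} and prove an entrywise local law. Section \ref{sec:flow} proves Theorem \ref{th:overlap}, which says that singular vectors with small singular values are equidistributed and that left and right vectors overlap little. The main tool is Lemma \ref{lem:flow}, where all errors are bounded by H\"older's inequality for Schatten norms. In Section \ref{sec:gauss} we treat matrices with a Gaussian component by reducing them to a small Gaussian matrix. Section \ref{sec:proof} completes the proof.

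Several ideas are borrowed. Following resolvents along characteristics goes back to Pastur; see \cite{vSW,CES}. Overlap bounds for i.i.d.\ matrices are proved in \cite{CEHS,O2}, and \cite{O2} uses them to reach a Gaussian component of the same size as ours, by partial Schur decomposition. Equidistribution is used to compare variance profiles in the Hermitian band matrix literature \cite{BYY,XYYY}, and the self-consistent bound on $|G_{ij}|^2$ in Lemma \ref{lem:local} is in the spirit of \cite{EKYY}. The reduction to a small Gaussian matrix is modeled on \cite{TV1}, and Lemma \ref{lem:smin} on \cite{SST}. Zeros of determinants of Gaussian analytic matrices are studied in \cite{Kri}.

\section{Presentation of the results}\label{sec:results}

\subsection{Notational preliminaries}

We write $\av u=n^{-1}\sum_iu_i$, and products of vectors are entrywise. The operator norm is $\|\cdot\|$, the Schatten norms are $\|\cdot\|_p$, and $\cO(a)$ denotes a matrix of operator norm $O(a)$. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is $1-O(n^{-A})$ for every $A$. We write $X\prec a$ if $|X|\le n^\eps a$ w.o.p.\ for every $\eps>0$. By a union bound and Lipschitz continuity, our estimates on resolvents hold simultaneously in $z$ and $\eta$.

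For $\eta>0$, set
\[
H=\begin{pmatrix}0&Y-z\\(Y-z)^*&0\end{pmatrix},\qquad G=(H-\ii\eta)^{-1},\qquad \Omega=(H^2+\eta^2)^{-1/4},\qquad E=\begin{pmatrix}0&I\\I&0\end{pmatrix},
\]
and $U_\eta(z)=\log\det\big((Y-z)^*(Y-z)+\eta^2\big)$. Indices of the two blocks are written $i$ and $j'$, and $P_1,P_2$ are the block projections. The matrices $\Omega=\diag(\Omega_1,\Omega_2)$ and $\im G$ are block diagonal. We have $G_{ii}=\ii g_i$ and $G_{j'j'}=\ii\gt_j$, with $g,\gt$ positive and $\av g=\av\gt$. A real vector $D$ is identified with the matrix $\diag(0,D)$.

\subsection{Model assumptions}

The constants $\delta\in(0,1/4]$, $L\in\mathbb N$ and $K,\kappa,C_p>0$ do not depend on $n$.

\begin{enumerate}[leftmargin=*,label={\bf A\arabic*},start=0]
\item\label{A0} (Moments). For every integer $p\ge3$, $\E|Y_{ij}|^p\le C_pV_{ij}n^{-\delta(p-2)}$.
\item\label{A1} (Spreading). The row sums of $V+V^\T$ are at most $K$, and all entries of $(V+V^\T)^L$ are at most $K/n$.
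\item\label{A2} (Irreducibility). All entries of $V+V^2+\dots+V^L$ are at least $1/(Kn)$.
\item\label{A3} (Bulk). $\kappa\le|z|\le\sqrt{\rho(V)}-\kappa$.
\end{enumerate}

We call $(Y,z)$ a \emph{standard pair} if \ref{A0}--\ref{A3} hold. A statement about all standard pairs is meant for fixed $\delta,L$ and every choice of $K,\kappa,C_p$. Implied constants may depend on the latter, but exponents do not. Note that \ref{A0} gives $V_{ij}\lesssim n^{-2\delta}$ and $Y_{ij}\prec n^{-\delta}$.

\subsection{Results from \cite{CHNR1,CHNR2}}

We use only the following facts, which hold for each fixed $n$; see \cite[Proposition 2.1 and Theorem 2.2]{CHNR2}.

\begin{prop}[Cook, Hachem, Najim and Renfrew]
For $s,\eta>0$, the system \eqref{ME} has a unique positive solution, and $\av r=\av\rt$. If $V$ is irreducible and $s^2<\rho(V)$, this solution converges as $\eta\downarrow0$ to a positive solution $(q,\qt)$ of \eqref{ME} with $\eta=0$.
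\end{prop}

\subsection{Statement of the results}

\begin{theo}[Bulk universality]\label{th:main}
Let $(Y_n,z_n)$ be standard pairs, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $Y_n$. Then $f_n(z_n)\asymp1$, and the point process
\[
\sum_{i=1}^n\delta_{\sqrt{\pi nf_n(z_n)}\,(\lambda_i-z_n)}
\]
converges in distribution, for the vague topology, to the Ginibre process.
\end{theo}

The proof rests on the following estimates. From now on $\theta=n^{-\delta/20}$ and $\qt=\qt(|z|)$.

\begin{theo}[Equidistribution and overlaps]\label{th:overlap}
For each $\gamma>0$ there is $c>0$ such that, for all standard pairs and $n^{-1+\gamma}\le\eta\le1$:
\begin{enumerate}
\item $\|\Omega D\Omega\|_2^2\prec\frac n\eta\big(\av{D\qt}^2+\theta^2+\sqrt\eta\big)$ for every deterministic bounded real vector $D$;
\item $\|\Omega E\Omega\|\prec\eta^{-1/2}$;
\item $\partial_z\partial_{\bar z}U_\eta(z)-\pi nf_n(z)\prec n(\eta+n^{-c})$.
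\end{enumerate}
\end{theo}

\subsection{Examples}

In each example $Y_{ij}=\sqrt{V_{ij}}X_{ij}$, with i.i.d.\ $X_{ij}$ having all moments finite.

\begin{example}[Weighted expanders]
Let $S$ be doubly stochastic with second singular value at most $n^{-\eps}$, and let $V_{ij}\asymp S_{ij}$. A product of more than $2/\eps$ factors $S$ or $S^\T$ has entries $(1+o(1))/n$, so \ref{A0}--\ref{A2} hold. Thus $V$ may carry arbitrary comparable weights on any Ramanujan graph of degree $n^{2\eps}$, or on the incidence matrix of a finite projective plane.
\end{example}

\begin{example}[Dense robustly irreducible profiles]
Let $V_{ij}\lesssim1/n$, and let $V$ be robustly irreducible in the sense of \cite{CHNR1,CHNR2}. After small entries are discarded, every vertex then has linearly many neighbors, and each proper set $S$ of vertices has at least $\min(c|S|,|S^c|)$ outside vertices with $c|S|$ in-neighbors in $S$. Starting from the neighbors of a vertex and using this a bounded number of times gives \ref{A2}. This includes the profile of \cite[Proposition 3.2]{CHNR2}, whose deterministic equivalent has an atom at zero.
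\end{example}

\begin{example}[Sparse block models]
Take a fixed irreducible pattern of equal blocks, and put a weighted expander in each nonzero block. Then \ref{A0}--\ref{A2} hold.
\end{example}

\begin{rem}
Some irreducibility is needed, since two equal diagonal blocks produce a superposition of two independent Ginibre processes. We do not treat real entries, the origin, the edge, or slowly mixing profiles such as bands of width $o(n)$.
\end{rem}

\section{The Master Equations and the entrywise law}\label{sec:local}

Let $s=|z|$. Fix a constant $\eta_*\ge1$ so large that, for $\eta=\eta_*$, the right side of \eqref{ME} is a contraction on nonnegative vectors in $\ell^\infty$.

\begin{lemma}\label{lem:ME}
Assume \ref{A1}--\ref{A3} and $0<\eta\le\eta_*$.
\begin{enumerate}
\item All entries of $r,\rt,\vp,\vpt$ are of order one.
\item Suppose that two vectors lie within a small constant of $r,\rt$ in $\ell^\infty$, solve \eqref{ME} up to an error $e$, and have averages differing by at most $e$. Then they lie within $O(e)$ of $r,\rt$.
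\item The derivatives of $r,\rt$ of any fixed order are bounded in $\ell^\infty$. They may be taken in $s$, in $\eta$, or along an affine family of profiles satisfying the assumptions.
\item $f_n(z)\asymp1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p=\vp\vpt/d$. Let $u=(x,y)$ be a variation of $(\log r,-\log\rt)$. The linearization of the right side of \eqref{ME} is
\[
\mathcal Ku=\big((1-p)\widetilde\Pi x+p\Pi y,\ \ p\widetilde\Pi x+(1-p)\Pi y\big),\qquad \Pi_{ij}=\frac{V_{ij}\rt_j}{\vp_i},\quad\widetilde\Pi_{ij}=\frac{V_{ji}r_j}{\vpt_i}.
\]
This matrix is nonnegative with row sums less than one, so the solution is smooth in the parameters.

(1) Let $m=\eta+\av r$. Iterating $\rt\le(\eta+V\rt)/s^2$ and its analogue for $r$, we get $r,\rt,\vp,\vpt\lesssim m$ from \ref{A1}. The function $\av{\log d}-n^{-1}r^\T V\rt$ has $\eta$-derivative $\av{r+\rt}\ge0$ and is bounded at $\eta_*$. As $r^\T V\rt\le n$, it follows that $\av{\log d}\lesssim1$. Since $d\ge\kappa^2$, for each $\beta>0$ there is a constant $\Lambda\ge1$ such that $d_i\le\Lambda$, and hence $\rt_i\ge(V\rt)_i/\Lambda$, outside a set of $\beta n$ indices.

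Let $\mu$ be the uniform probability vector on any set of at least $n/4$ indices. We iterate the last inequality. Paths through the exceptional set contribute $O(\beta m)$, so
\[
\mu^\T\vp\ge\Lambda^{-L}\big(\mu^\T V^l\rt-C\beta m\big),\qquad1\le l\le L.
\]
For small $\beta$, averaging over $l$ and using \ref{A2} and $\vp\ge\eta$ gives $\mu^\T\vp\gtrsim m$. Hence $\vp_i\gtrsim m$ for more than $3n/4$ indices, and the same holds for $\vpt$. Then $d_i\gtrsim m^2$ for half of the indices, which forces $m\lesssim1$ and $d\lesssim1$. Now $\rt\gtrsim\eta+V\rt$, so $\rt\gtrsim m$ by \ref{A2}, and likewise $r\gtrsim m$. Finally, $V\rt\le d\rt$ gives $\rho(V)\le s^2+Cm^2$, so $m\gtrsim1$.

(2) and (3). By (1) and \ref{A2}, the entries of $\mathcal K'=L^{-1}\sum_{l=1}^L\mathcal K^l$ are at least $c/n$. Let $\Delta(u)=\av{rx+\rt y}$ be the variation of $\av r-\av\rt$. For small $c'$, the map $u\mapsto\mathcal K'u-c'\Delta(u)\mathbf1$ is given by a nonnegative matrix with row sums at most $1-c''$. Therefore
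\[
\|u\|_{\ell^\infty}\lesssim\|u-\mathcal Ku\|_{\ell^\infty}+|\Delta(u)|.
\]
Taylor expansion gives (2), and repeated differentiation gives (3).

(4) The upper bound follows from (3). The lower bound is that of \cite[Section 6.2]{CHNR2}; we give a short proof with uniform constants. At $\eta=0$ we have $F_n=\av{1-p}$, and $\Pi,\widetilde\Pi$ are Markov matrices that preserve $p$. Let $(x,y)$ be the derivative of $(\log q,-\log\qt)$ in $\log s^2$, and put $v=1-\widetilde\Pi x+\Pi y$ and $e=1-pv$. Differentiating \eqref{ME},
\[
x=\widetilde\Pi x-e,\qquad y=\Pi y+e,\qquad \pi s^2f_n=\av{p(1-p)v}.
\]
The first identity gives $\av{pe}=0$, that is, $\av{p^2v}=\av p$. Since $\Pi,\widetilde\Pi$ contract $\ell^2(p)$, we have $\av{pe^2}\ge2\av{pe\,\widetilde\Pi x}$ and $\av{pe^2}\ge-2\av{pe\,\Pi y}$. Adding these gives $\av{pe^2}\ge\av{pe(1-v)}$, or equivalently
\[
\av{p(1-p)v}\ge\av{p^2(1-p)v^2}.
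\]
The right side is at least $c\av{p^2v}^2\gtrsim1$.
\end{proof}

Let $G_{[ij]}$ be the $2\times2$ block of $G$ with rows $i,i'$ and columns $j,j'$, and put $\Psi=n^{-\delta}+(n\eta)^{-1/2}$.

\begin{lemma}\label{lem:local}
For a standard pair, $\gamma>0$ and $n^{-1+\gamma}\le\eta\le\eta_*$,
\[
\Lambda:=\max_{i,j}\Big\|G_{[ij]}-\frac{\delta_{ij}}{d_i}\begin{pmatrix}\ii\vpt_i&-z\\-\bar z&\ii\vp_i\end{pmatrix}\Big\|\prec\Psi.
\]
\end{lemma}

\begin{proof}
Rosenthal's inequality and \ref{A0} give, for coefficients independent of the entries involved,
\[
\sum_lY_{il}a_l\prec\Big(\sum_lV_{il}|a_l|^2\Big)^{1/2}+n^{-\delta}\max_l|a_l|,
\]
and similarly for columns. They also bound $\sum_l(|Y_{il}|^2-V_{il})a_l$ and $\sum_{l\ne i}Y_{il}Y_{li}a_l$ by $n^{-\delta}\max|a_l|$. By decoupling, off-diagonal quadratic forms in the entries of row and column $i$ are dominated by their largest coefficient.

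Let $G^{(i)}$ be the resolvent with the indices $i,i'$ removed, so that $G^{(i)}_{[lj]}=G_{[lj]}-G_{[li]}G_{[ii]}^{-1}G_{[ij]}$. Work on the event $\Lambda\le n^{-\eps}$, where $\eps=\min(\delta,\gamma)/4$. Fix $j$ and set $u_i=\|G_{[ij]}\|^2\mathbf 1_{i\ne j}$. From $G_{[ij]}=-G_{[ii]}\sum_{l\neq i}H_{[il]}G^{(i)}_{[lj]}$ we get
\[
u_i\prec n^{-2\delta}+\big((V+V^\T)u\big)_i+n^{-2\eps}u_i.
\]
Absorb the last term and iterate $L$ times. By \ref{A1} and the identity $GG^*=\eta^{-1}\im G$,
\[
u_i\prec n^{-2\delta}+\av u\lesssim\Psi^2 .
\]
Schur's formula now gives
\begin{equation}\label{schur}
G_{[ii]}^{-1}=-\begin{pmatrix}\ii(\eta+V\gt)_i&z\\\bar z&\ii(\eta+V^\T g)_i\end{pmatrix}+O_\prec(\Psi).
\end{equation}
So $g,\gt$ solve \eqref{ME} up to $O_\prec(\Psi)$, and Lemma \ref{lem:ME}(2) gives $\Lambda\prec\Psi$ on the event considered. At $\eta=\eta_*$, the bounds $\|G^{(i)}\|\le1$ and $V_{il}\lesssim n^{-2\delta}$ give $u_i\prec n^{-2\delta}$ and \eqref{schur} directly, and contraction gives $\Lambda\prec n^{-\delta}$. Since $\Psi\lesssim n^{-2\eps}$, the lemma follows by continuity in $\eta$ along a polynomially fine grid.
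\end{proof}

In particular $\im G_{xx}\asymp1$ w.o.p. By the usual dyadic argument, the number of singular values of $Y-z$ below $x$ is w.o.p.\ of order $nx$, for $n^{-1+\gamma}\le x\le c$.

\section{Proof of Theorem \ref{th:overlap}}\label{sec:flow}

Throughout this section $\eta\ge n^{-1+\gamma}$. For $B=E$ or $B=D$, put
\[
\xi_p(B)=\tr(B\im G)^p,\qquad\text{so that}\qquad\xi_2(E)=2\,\partial_z\partial_{\bar z}U_\eta .
\]
A bounded deterministic real vector $D$ is \emph{balanced} if $\av{D\qt}=0$. Since $\|H\|\le n$ w.o.p., we have, for $\eta'\le\eta''$,
\begin{equation}\label{dyadic}
\Omega(\eta)^2\lesssim\sum_{l\ge0:\ 2^l\eta\le n}\im G(2^l\eta),\qquad \im G(\eta')\le\frac{\eta''}{\eta'}\im G(\eta''),\qquad\Omega(\eta')^2\le\frac{\eta''}{\eta'}\Omega(\eta'')^2 .
\end{equation}
By Lemma \ref{lem:local}, $(\Omega^2)_{xx}\prec1$ and $\|\Omega^2\|_2^2\prec n/\eta$.

\subsection{A flow of profiles}

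Fix a standard pair $(Y,z)$ and define
\[
V^\flat=\frac{(V\qt)(V^\T q)^\T}{q^\T V\qt},\qquad V^\circ=V-V^\flat,\qquad\text{so that}\quad V^\circ\qt=0,\quad(V^\circ)^\T q=0 .
\]
By Lemma \ref{lem:ME}, $c_*/n\le V^\flat_{ij}\lesssim1/n$ for some constant $c_*>0$.

Let $T$ be $V$ or $V^\circ$. By \ref{A1}, the entries of $(T^\T T)^L$ are $O(1/n)$. For $\lambda>0$ and any vector $\alpha$ with entries in a Hilbert space, the spectral theorem gives
\begin{equation}\label{split}
\|T\alpha\|_{\ell^2}\le\lambda\|\alpha\|_{\ell^2}+\lambda^{1-2L}\|(T^\T T)^L\alpha\|_{\ell^2}.
\end{equation}
For $T=V^\circ$, each row of $n(T^\T T)^L$ is balanced.

Let $b_{ij}(\tau)$ be independent Bernoulli variables of mean $1-\tau$. Let $N$ have independent circular Gaussian entries with variances $V^\flat_{ij}-c_*/n$. Set
\[
Y^\tau_{ij}=b_{ij}(\tau)Y_{ij}+\sqrt\tau N_{ij},\qquad\eta_\tau=\eta+c_*\av q\,\tau .
\]
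For $\tau=o(1)$ the pair $(Y^\tau,z)$ is standard, and its $q,\qt,f_n$ differ from those of $Y$ by $O(\tau)$. By ``the flow'' we mean $(Y^\tau,\eta_\tau)$, run from $\tau=0$ until $\eta_\tau$ reaches a given value $\eta_{\rm top}$.

Write $G^+=G$ and $G^-=G^*$. For $a\ge1$, let $T_a$ denote any of the traces
\[
\tr\big(P_\alpha G^\pm B(\im G\,B)^{a-1}G^\pm\big),\qquad\alpha=1,2.
\]

\begin{lemma}\label{lem:flow}
Given $p\ge1$ and $\gamma,c_0>0$, there is $c>0$ with the following property. Let $\eta\le\eta_{\rm top}\le n^{-c_0}$, and let $\xi_*$ and $\fa,\fc,\fw>0$ be deterministic and of polynomial size. Suppose that along the flow:
\begin{enumerate}[label=(\roman*)]
\item $\|\Omega D\Omega\|_2\prec n^{-c_0}(n/\eta_\tau)^{1/2}$ for every $D$ that is balanced for $(Y,z)$;
\item $\|\Omega B\Omega\|_p^p\prec\fw$ if $p\ge2$, or $(n\eta_\tau)^{1/2}\|\Omega B\Omega\|_2\prec\fw$ if $p=1$;
\item $n^{-1}T_aT_{p-a}\prec\fc/\eta_\tau$ for $1\le a<p$.
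\end{enumerate}
If $\xi_p(B)-\xi_*\prec\fa$ at the end of the flow, then $\xi_p(B)-\xi_*\prec\fa+\fc+n^{-c}\fw$ at $\tau=0$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_p(B)$ and $F=(\xi-\xi_*)^{2m}$ for a fixed integer $m\geq2$. In this proof $\eta$ stands for $\eta_\tau$. Exceptional events are negligible because $\|G\|\le n$.

\emph{Chains.} A chain of order $a$ is a product $C=G^\pm BG^\pm\cdots BG^\pm$ with $a$ factors $B$. It equals $\Omega A\Omega$, where $A$ is a product of unitary matrices and $a$ copies of $\Omega B\Omega$. Put $v_x=\Omega e_x$ and
\[
w_x=\sum_C\big\langle v_x,(|A|+|A^*|)v_x\big\rangle^{p/a},
\]
the sum being over chains of order $1\le a\le p$. By Cauchy--Schwarz, $|C_{xy}|\le(w_xw_y)^{a/2p}$ for $a\ge1$, and $C_{xy}\prec1$ for $a=0$. Since $|v_x|\prec1$, Jensen's inequality moves the power $p/a$ onto $|A|$ and $|A^*|$. H\"older's inequality for Schatten norms and (ii) then give
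\begin{equation}\label{weights}
\max_xw_x\prec\fw,\qquad\sum_xw_x\prec\fw/\eta .
\end{equation}
For $p=1$ we used $\tr(\Omega^2|A|)\le\|\Omega^2\|_2\|A\|_2$ instead.

A derivative of $\xi$ in the entry $(i,j)$ is a sum of products of chain entries with indices in $\{i,j'\}$, and the orders of the chains add up to $p$. It is therefore $O_\prec(w_i+w_{j'})$. This bound persists if the entry is changed by $O_\prec(n^{-\delta})$. Indeed, the new resolvent is $G-G_{\cdot I}\,\cO(1)\,G_{I\cdot}$ with $I=\{i,j'\}$, so the new chain entries on $I$ are polynomials in the old ones, with the same total order.

\emph{The generator.} Differentiate the law of each $b_{ij}$ in $\tau$ and Taylor expand, using an independent copy of $Y_{ij}$. By \ref{A0} and $\E Y_{ij}^2=0$,
\begin{equation}\label{gen}
\frac d{d\tau}\E F=c_*\av q\,\E\partial_\eta F-\sum_{i,j}\Big(V^\circ_{ij}+\frac{c_*}n\Big)\E\,\partial_{ij}\bar\partial_{ij}F+O\Big(n^{-\delta+o(1)}\sum_{i,j}V_{ij}\,\E F^{(3)}_{ij}\Big).
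\end{equation}
Here $F_{ij}^{(3)}$ bounds the third derivatives in the entry $(i,j)$ over the perturbations just described. By \eqref{weights} and the bound on the row and column sums of $V$, the last term is at most
\[
n^{-\delta+o(1)}\eta^{-1}\sum_{l=1}^3\fw^l\,\E\big(|\xi-\xi_*|+n^{-\delta}\fw\big)^{2m-l}.
\]
Next, $\partial\bar\partial F=F'\partial\bar\partial\xi+F''|\partial\xi|^2$. Moreover $\partial_{ij}\bar\partial_{ij}\xi$ is a sum of terms $C_{ii}C'_{j'j'}$, with chains of orders $a+b=p$.

\emph{Terms with $F'$ and $c_*/n$.} We have $n^{-1}\sum_{ij}\partial_{ij}\bar\partial_{ij}G^\pm=\av g\,\partial_\eta G^\pm$. So the terms in which both derivatives fall on the same factor $\im G$ combine with the first term of \eqref{gen} into $c_*(\av q-\av g)\partial_\eta\xi$. This is $O_\prec((\Psi+\eta)\fw/\eta)$ by Lemma \ref{lem:local} and \eqref{weights}. The remaining terms have the form $n^{-1}T_aT_{p-a}$ and are $O_\prec(\fc/\eta)$.

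\emph{Terms with $F'$ and $V^\circ$.} If $b=0$, the diagonal of $C'$ is $\pm\ii\gt$, and $V^\circ\gt=V^\circ(\gt-\qt)\prec\Psi+\eta$ entrywise. The contribution is $O_\prec((\Psi+\eta)\fw/\eta)$. The case $a=0$ is symmetric.

For $a,b\ge1$, let $\Phi(A)$ be the diagonal of either diagonal block of $\Omega A\Omega$. For $1\le u\le\infty$, Jensen's inequality gives $\|\Phi(A)\|_{\ell^u}\prec\eta^{-1/u}\|A\|_u$, uniformly in $A$. For the second block, $\sum_jD_j\Phi(A)_j=\tr(A\,\Omega D\Omega)$. Hence (i) and \eqref{split} with $\lambda=n^{-c_0/2L}$ give
\[
\|V^\circ\Phi(A)\|_{\ell^2}\prec n^{-c_0/2L}\eta^{-1/2}\|A\|_2 .
\]
Complex interpolation with $u=1$ or $u=\infty$ yields $\|V^\circ\Phi(A)\|_{\ell^{p/b}}\prec n^{-c}\eta^{-b/p}\|A\|_{p/b}$. By H\"older's inequality the contribution is $O_\prec(n^{-c}\fw/\eta)$.

\emph{Terms with $F''$.} We claim that, for a chain $C=\Omega A\Omega$ of order $p$,
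\[
\sum_{i,j}(V_{ij}+n^{-1})|C_{j'i}|^2\prec n^{-c}\fw^2/\eta .
\]
Since $\|A\|_2\prec\fw$, the part with $n^{-1}$ is $O_\prec(\fw^2/(n\eta^2))$. For the other part, write $A=|A^*|^{1/2}\mathcal U|A|^{1/2}$ with $\mathcal U$ unitary. Then $|C_{j'i}|^2=\tr(\alpha_j\beta_i)$, where $\alpha_j=|A^*|^{1/2}v_{j'}v_{j'}^*|A^*|^{1/2}$ and $\beta_i=\mathcal U|A|^{1/2}v_iv_i^*|A|^{1/2}\mathcal U^*$. For the Hilbert--Schmidt norm, \eqref{weights} gives $\|\alpha\|_{\ell^2},\|\beta\|_{\ell^2}\prec\fw\eta^{-1/2}$. Each entry of $(V^\T V)^L\alpha$ is a positive matrix bounded by $O(n^{-1})\sum_j\alpha_j$, and $\sum_j\alpha_j\le|A^*|/\eta$. Thus
\[
\|(V^\T V)^L\alpha\|_{\ell^2}\prec(n\eta)^{-1/2}\,\fw\eta^{-1/2},
\]
and \eqref{split} with $\lambda=(n\eta)^{-1/4L}$ proves the claim.

\emph{Conclusion.} Decrease $c$ and put $e=\fc+n^{-c}\fw$. We have shown that
\[
\Big|\frac d{d\tau}\E F\Big|\le\frac{n^{o(1)}}{\eta_\tau}\sum_{l=1}^3e^l\,\E(|\xi-\xi_*|+e)^{2m-l}\le\frac1{\eta_\tau}\Big(\frac{\E F}{\log n}+n^{o(1)}e^{2m}\Big).
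\]
Since $\int d\tau/\eta_\tau\lesssim\log n$, Gronwall's lemma gives $\E F\le n^{o(1)}(\fa+e)^{2m}$ at $\tau=0$. As $m$ is arbitrary, the lemma follows.
\end{proof}

Each induction below concerns all standard pairs at once, so its hypothesis applies to $Y^\tau$. Each has a bounded number of steps.

\subsection{Proof of part (1)}

We prove that, for balanced $D$,
\begin{equation}\label{que}
\xi_2(D)\prec n(1+\theta^2/\eta).
\end{equation}
If \eqref{que} holds at all scales $\eta\ge\eta_1$, then so does part (1). Indeed, for $\eta_1\le\eta'\le\eta''$,
\[
\tr\big(\im G(\eta')D\im G(\eta'')D\big)\prec\min\Big(\frac{\eta''}{\eta'}\xi_2(D;\eta''),\frac n{\eta''}\Big)\prec\frac{n\theta^2}{\eta'}+\frac n{\sqrt{\eta'}},
\]
and we sum using \eqref{dyadic}. A general $D$ differs from a balanced one by $O(|\av{D\qt}|)P_2$.

\emph{Large scales.} The case $\eta\ge1$ is trivial, so let $\theta^4\le\eta\le1$. Put $x=\theta^{20}=n^{-\delta}$ and $G^x=(H-\ii\eta-\ii xD)^{-1}$. As $\|G^x-G\|\lesssim\theta^{12}$, the derivation of \eqref{schur} applies to $G^x$. Its diagonal entries $g^x,\gt^x$ therefore solve \eqref{ME} up to $O_\prec(x)$. The block structure gives the exact identity $\eta\av{g^x}=\av{(\eta+xD)\gt^x}$, and $\av{D\gt^x}\prec\eta$ because $D$ is balanced. So Lemma \ref{lem:ME}(2) shows that $\gt^x-\gt\prec x$. Since $G^x-G=\ii xGDG+\cO(x^2\eta^{-3})$, we get $(GDG)_{j'j'}\prec1$. Hence $\xi_2(D)=-\tr(GDGD)\prec n$.

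\emph{Induction.} Suppose \eqref{que} holds for $\eta\ge\eta_1$, where $\eta_1\le\theta^4$, and let $\eps>0$ be small. By \eqref{dyadic},
\begin{equation}\label{apriori}
\|\Omega D\Omega\|_2\prec n^\eps\theta(n/\eta)^{1/2}\qquad\text{for}\quad \eta_1n^{-\eps}\le\eta\le2\theta^4 .
\end{equation}
We use flows with $\eta_{\rm top}=\theta^4$. Along them $\av{D\qt}=O(\theta^4)$, so \eqref{apriori} and (i) remain valid.

Let $\mu(\eta)=n^{-1}\xi_1(D)=\av{D\gt}$. At scales of order $\theta^4$ we have $\mu\prec\theta^4$ by Lemma \ref{lem:local}. Lemma \ref{lem:flow} with $p=1$ and $\fw=n^{1+\eps}\theta$ gives $\mu\prec n^{-c}\theta$ on the range \eqref{apriori}, for some $c>0$ independent of $\eps$. Moreover
\[
|\partial_\eta^2\mu|\lesssim n^{-1}|\tr G^3D|\le(n\eta)^{-1}\|\Omega^2\|_2\|\Omega D\Omega\|_2\prec n^\eps\theta/\eta^2 .
\]
Interpolation on $[\eta,2\eta]$ gives $\partial_\eta\mu\prec n^{(\eps-c)/2}\theta/\eta$. These bounds hold for $Y^\tau$ as well.

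With $M=Y-z$, each trace $T_1$ is a linear combination of $\tr D(M^*M+\eta^2)^{-1}$ and $\eta^2\tr D(M^*M+\eta^2)^{-2}$. Thus $|T_1|\lesssim n(|\mu|/\eta+|\partial_\eta\mu|)$. Apply Lemma \ref{lem:flow} with $p=2$, $\xi_*=0$ and
\[
\fa=n,\qquad\fc=n^{1+\eps-c}\theta^2/\eta,\qquad\fw=n^{1+2\eps}\theta^2/\eta .
\]
For $\eps$ small in terms of $\gamma,\delta,L$, this proves \eqref{que} for $\eta\ge\eta_1n^{-\eps}$. Part (1) follows. In particular, hypothesis (i) holds from now on for every flow with polynomially small $\eta_{\rm top}$.

\subsection{Proof of parts (2) and (3)}

\emph{Step 1: part (3) holds for $\eta\ge\theta^4$.} By Lemma \ref{lem:local},
\begin{equation*}
n^{-1}\partial_zU_\eta=-n^{-1}\sum_iG_{i'i}=\bar z\av{1/d}+O_\prec(n^{-\delta}).
\end{equation*}
The second derivatives in $z$ of the left side are $O(\eta^{-3})$. By Lemma \ref{lem:ME}(3), $\partial_{\bar z}(\bar z\av{1/d})=\pi f_n+O(\eta)$. Taking finite differences gives (3) with error $O_\prec(n\eta+n^{1-\delta/2}\eta^{-3/2})=O_\prec(n\eta)$.

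\emph{Step 2: if $\xi_2(E)\prec n$ for $\eta\ge\eta_1$, then (2) holds for $\eta\ge\eta_1$.} Fix an even $p\ge4$ and $\eps>0$, and put $\mathcal N(\eta)=n^{1+p\eps}\eta^{-p/2}$. We show that $\xi_p(E)\prec\mathcal N(\eta)$. This is trivial for $\eta\ge n^{-\eps}$. Suppose it holds for $\eta\ge\eta_2$. Let $Z=(\im G)^{1/2}E(\im G)^{1/2}$, so that $\xi_p(E)=\|Z\|_p^p$. For $\eta_2\le\eta'\le\eta''$,
\[
\|(\im G(\eta'))^{1/2}E(\im G(\eta''))^{1/2}\|_p^p\le(\eta''/\eta')^{p/2}\xi_p(E;\eta'')\prec\mathcal N(\eta').
\]
By \eqref{dyadic}, $\|\Omega E\Omega\|_p^p\prec\mathcal N'(\eta):=n^{p\eps'}\mathcal N(\eta)$ for $\eta\ge\eta_2n^{-\eps'}$, where $\eps'>0$ will be small.

We check (iii) at a scale $\eta\ge\max(\eta_1,\eta_2n^{-\eps'})$, writing $k=n\eta$. We may assume $a\ge2$, and put $b=p-a$. As in \eqref{weights},
\[
|T_b|\le\sum_xw_x^{b/p}\prec n(\mathcal N'/k)^{b/p}.
\]
Since $G^\pm P_\alpha G^\pm=(\im G)^{1/2}\cO(1/\eta)(\im G)^{1/2}$, we also have $|T_a|\lesssim\eta^{-1}\|Z\|_a^a$. Now
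\[
\|Z\|_2\prec\sqrt n\le\eta^{1/p}k^{1/2-1/p}\mathcal N'^{\,1/p},\qquad\|Z\|_p\prec\mathcal N'^{\,1/p}.
\]
As $2\le a\le p-1$, interpolation gives $\|Z\|_a^a\prec\eta^{2/p^2}k^{1-a/p}\mathcal N'^{\,a/p}$. Altogether $n^{-1}T_aT_b\prec\eta^{2/p^2}\mathcal N'/\eta$.

Apply Lemma \ref{lem:flow} with $\eta_{\rm top}=n^{-\eps}$, $\xi_*=0$, $\fa=\mathcal N(\eta)$, $\fw=\mathcal N'(\eta)$ and $\fc=n^{-2\eps/p^2}\fw$. For small $\eps'$, it extends the bound $\xi_p(E)\prec\mathcal N(\eta)$ to $\eta\ge\max(\eta_1,\eta_2n^{-\eps'})$. By induction, $\|\Omega E\Omega\|\prec n^{1/p+\eps}\eta^{-1/2}$ for $\eta\ge\eta_1$. Since $p$ and $\eps$ are arbitrary, (2) follows.

\emph{Step 3: if (2) holds for $\eta\ge\eta_1$, then (3) holds for $\eta\ge\eta_1n^{-\eps}$,} with $\eps$ small in terms of $\gamma,\delta,L$. On this range $\|\Omega E\Omega\|\prec n^\eps\eta^{-1/2}$ by \eqref{dyadic}. Split $\Omega E\Omega$ into dyadic spectral blocks of $|H|$. A block whose lower energy is $\eta'\in[\eta,1]$ has rank $O(n\eta')$ and norm $O_\prec(n^\eps\eta'^{-1/2})$, and energies above $1$ contribute $O(n)$ to the squared Hilbert--Schmidt norm. Hence $\|\Omega E\Omega\|_2^2\prec n^{1+2\eps}$.

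Since $G^*=-(P_1-P_2)G(P_1-P_2)$, each $T_1$ is a linear combination of the $z$- and $\bar z$-derivatives of $\tr P_\alpha G=\ii n\av g$. The second derivatives of $\av g$ are at most
\[
Cn^{-1}\|\Omega\|_2^2\,\|\Omega E\Omega\|^2\prec n^{2\eps}/\eta .
\]
Also $\av g=\av r+O_\prec(\Psi)$, and $\av r$ has bounded derivatives. Finite differences with step $n^{-\eps}\sqrt{\Psi\eta}$ give $T_1\prec n(1+n^\eps\sqrt{\Psi/\eta})$. Lemma \ref{lem:flow} with $p=2$, $\eta_{\rm top}=\theta^4$, $\xi_*=2\pi nf_n(z)$ and
\[
\fa=n\theta^4,\qquad\fc=n(\theta^4+n^{2\eps}\Psi),\qquad\fw=n^{1+2\eps}
\]
proves the claim.

Part (3) implies $\xi_2(E)\prec n$. Starting from Step 1 and alternating Steps 2 and 3, we reach $\eta=n^{-1+\gamma}$. \qed

\section{Matrices with a Gaussian component}\label{sec:gauss}

A \emph{Ginibre matrix} of size $m$ has i.i.d.\ circular Gaussian entries of variance $1/m$.

\begin{prop}\label{prop:gauss}
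Let $t\asymp n^{-1+b}$ with $0<b<1/2$. Let $\widehat Y=Y'+\sqrt t\,\Gamma$, where $\Gamma$ is a Ginibre matrix independent of $Y'$. If $(Y',z_0)$ and $(\widehat Y,z_0)$ are standard pairs, then Theorem \ref{th:main} holds for $(\widehat Y,z_0)$.
\end{prop}

In this section $H,G,\Omega,U_\eta,f_n$ refer to $\widehat Y$, and $z(\zeta)=z_0+\zeta/\sqrt{\pi nf_n(z_0)}$.

\subsection{The smallest singular value}

\begin{lemma}\label{lem:smin}
Let $z=z_0+o(1)$ and $1\le l\le nt$. Let $M_*$ be obtained from $\widehat Y-z$ by deleting $l-1$ rows, in an orthonormal basis that depends only on $Y'$. Then, for $0<x\le1$ and every fixed $A$,
\[
\PP\big(\smin(M_*)\le xl/n\big)\le(Cx\log^2n)^l+O(n^{-A}).
\]
\end{lemma}

\begin{proof}
Condition on $Y'$ and write $M_*=A_*+\sqrt t\,\Gamma_*$. Let $\eta=t\log^3n$, and let $\Theta=\diag(\Theta_1,\Theta_2)$ be the matrix $\Omega(\eta)$ built from $A_*$. By Lemma \ref{lem:local} and interlacing we may assume $\tr\Theta^2\lesssim n\log n$. Chevet's inequality gives
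\[
\E\|\Theta_1\sqrt t\,\Gamma_*\Theta_2\|\lesssim(t\eta^{-1}\log n)^{1/2}=o(1).
\]
By Gaussian concentration this norm is w.o.p.\ at most $1/2$. In that case the Hermitized resolvent $G_*$ of $M_*$ satisfies $\im G_*(\eta)\le2\Theta^2$. If also $\smin(M_*)\le\eta$, the corresponding left singular vector $u$ satisfies $\langle u,\Theta_1^2u\rangle\ge1/(4\eta)$. Call this event $\mathcal E$.

Let $M_*^+$ be the pseudo-inverse. For fixed $y$, the ratio $|y|/|M_*^+y|$ is the distance from one row of $M_*$ to the span of the others, in a suitable orthonormal basis. Its square stochastically dominates $t/n$ times a Gamma variable of shape $l$. Hence
\begin{equation}\label{dist}
\E|M_*^+y|^l\le\big(Cn|y|^2/(tl)\big)^{l/2}.
\end{equation}
Now let $y$ be an independent circular Gaussian vector of covariance $\Theta_1^2$. Then $\E|y|^l\le(Cn\log n)^{l/2}$. On $\mathcal E$,
\[
\E_y|M_*^+y|^l\ge\smin^{-l}\,\E_y|\langle u,y\rangle|^l\ge\smin^{-l}(cl/\eta)^{l/2}.
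\]
So $\E[\smin^{-l}\mathbf 1_{\mathcal E}]\le(Cnl^{-1}\log^2n)^l$, and Markov's inequality concludes.
\end{proof}

Applying \eqref{dist} with $l=1$ to the coordinate vectors also gives
\begin{equation}\label{crude}
\PP\big(\smin(\widehat Y-z)\le x\big)\le n^Cx\qquad\text{for all }x>0.
\end{equation}

\subsection{Reduction to a small matrix}

Put $\ell=\lfloor(nt)^{1/4}\rfloor$ and $R=\ell^{1/10}$.

\begin{lemma}\label{lem:reduce}
There are a $\sigma$-field $\mathcal F$, a Ginibre matrix $\Xi$ of size $\ell$ independent of $\mathcal F$, and an $\mathcal F$-measurable series $Q(\zeta)=\sum_{m\ge0}Q_m\zeta^m$ with the following property. For each $\eps>0$, on an $\mathcal F$-measurable event of overwhelming probability,
\begin{equation}\label{Qbounds}
\|Q_0\|\lesssim\ell^{-3/2},\qquad\|Q_m\|\le(n^\eps\ell^{-1/2})^m\quad(m\ge1),
\end{equation}
and $\det(\widehat Y-z(\zeta))$ equals $\det(\Xi+Q(\zeta))$ times a nonvanishing analytic function on $|\zeta|\le2R$.
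\end{lemma}

\begin{proof}
Let $P$ be the projection on the left singular vectors of $Y'-z_0$ that belong to its $\ell$ smallest singular values. Split the rows of $M=\widehat Y-z_0$ accordingly into $M_P=A_P+\sqrt t\,\Gamma_P$ and $M_*$. Then $\Gamma_P$ is independent of $(Y',M_*)$. By Lemmas \ref{lem:local} and \ref{lem:smin}, w.o.p.
\[
\|A_P\|\lesssim\ell/n,\qquad\smin(M_*)\ge n^{-\eps}\ell/n .
\]
Let $\eta=n^\eps\ell/n$ and $\Omega=\Omega(\eta)$. We first transfer Theorem \ref{th:overlap}(2) from $M$ to $M_*$.

For $\eta\le\eta'\le1$, Schur's formula reads
\[
(\im G(\eta'))_{PP}^{-1}=\eta'+M_PSM_P^*,\qquad S=\eta'(M_*^*M_*+\eta'^2)^{-1}.
\]
By interlacing $\tr S\asymp n$, while $\ell\|S\|=o(n)$. Gaussian concentration therefore puts the spectrum of $\Gamma_PS\Gamma_P^*$ between two positive constants. The part $A_PSA_P^*$ is $\cO(\ell/n)$, and $\ell/n=o(t)$. Hence
\[
\eta'+ct\le(\im G(\eta'))_{PP}^{-1}\le\eta'+Ct .
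\]
The lower bound and \eqref{dyadic} give $\|P\Omega_1\|^2\lesssim t^{-1}\log n$. The upper bound gives $\|\eta'PH^2(H^2+\eta'^2)^{-1}P\|\lesssim t$. Summing over dyadic $\eta'$ and using $\|M_P\|^2\lesssim t$, we get $\|P\Omega_1^{-1}\|^2\lesssim t\log n$.

The Hermitized resolvent of $M_*$, extended by zero, is thus
\[
G_*=G-GP\,G_{PP}^{-1}\,PG=\Omega\,\cO(\log n)\,\Omega .
\]
Regard $M_*^+$ as an $n\times n$ matrix that vanishes on the range of $P$. Let $W_0$ be an orthonormal basis of $\ker M_*$, which almost surely has dimension $\ell$. The singular value decomposition gives $W_0W_0^*\le\eta\,(\im G_*)_{22}$ and
\[
M_*^+=(G_*)_{21}+(\im G_*)_{22}^{1/2}\,\cO\big(\eta/\smin(M_*)\big)\,(\im G_*)_{11}^{1/2}.
\]
So $M_*^+=\Omega_2\cO(n^{3\eps})\Omega_1$ and $W_0=\Omega_2\cO(n^\eps\sqrt\eta)$. Theorem \ref{th:overlap}(2) says that $\|\Omega_1\Omega_2\|\prec\eta^{-1/2}$. Put $W_m=(M_*^+)^mW_0$ and $\Lambda=n^{C\eps}(n/\ell)^{1/2}$, with $C$ a large absolute constant. Then the spectral radius of $M_*^+$ is at most $\Lambda$, and for all $m\ge0$,
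\begin{equation}\label{Wm}
\|W_m\|\lesssim n^{\eps}\Lambda^m,\qquad\|PW_m\|\le\|P\Omega_1^{-1}\|\,\|\Omega_1\Omega_2\|\,\|\Omega_2^{-1}W_m\|\lesssim n^{3\eps}\sqrt t\,\Lambda^m .
\end{equation}

For $|h|\Lambda<1$, the matrix $W(h)=\sum_mh^mW_m$ is annihilated by the rows of $M-h$ orthogonal to $P$. Since $W_m\perp W_0$ for $m\ge1$, the matrix $[M_*^+,W(h)]$, with $M_*^+$ restricted to those rows, has constant nonzero determinant. Multiplying $M-h$ by it gives
\[
\det(M-h)=\text{const}\cdot\det(I-hM_*^+)\cdot\det\big((M_P-hP)W(h)\big).
\]
Divide the last matrix by $\sqrt{t\ell/n}$. It becomes $\Xi+Q$, where $\Xi=\sqrt{n/\ell}\,\Gamma_PW_0$ and
\[
\sqrt{t\ell/n}\;Q=A_PW_0+\sum_{m\ge1}h^m\big((A_P+\sqrt t\,\Gamma_P)W_m-PW_{m-1}\big).
\]
Let $\mathcal F$ be generated by $Y'$, $M_*$ and $\Gamma_P(I-W_0W_0^*)$. Then $\Xi$ is a Ginibre matrix independent of $\mathcal F$, and $Q$ is $\mathcal F$-measurable. Since $W_m$ has $\ell$ columns and is independent of $\Gamma_P$, w.o.p.\ $\|\Gamma_PW_m\|\lesssim\sqrt{m\ell/n}\,\|W_m\|$ for all $m\ge1$. Substitute $h=z(\zeta)-z_0$, use \eqref{Wm}, and rename $\eps$ to obtain \eqref{Qbounds}. The bounds on $Q$ and on the spectral radius of $M_*^+$ define the required $\mathcal F$-measurable event.
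\end{proof}

\subsection{Two facts on small Gaussian matrices}

Let $\Xi$ be a Ginibre matrix of size $\ell$. For deterministic $Q$, put $\mathcal D(Q)=\E\log|\det(\Xi+Q)|^2$. Let $e_m$ be the $m$th elementary symmetric function, applied to eigenvalues.

\begin{lemma}\label{lem:logdet}
If $\|Q\|\,\|Q\|_2\le1$ and $\|Q\|_2^4\le\ell$, then $\mathcal D(Q)-\mathcal D(0)=\|Q\|_2^2+O(\log\ell)$.
\end{lemma}

\begin{proof}
We may assume $Q=\diag(b_i)$ with $b_i\ge0$. Expanding the determinant,
\[
\frac{\E|\det(\Xi+Q)|^2}{\ell!/\ell^\ell}=\sum_me_m(Q^*Q)\frac{\ell^m(\ell-m)!}{\ell!}\le\sum_{m\le\ell}\frac{\|Q\|_2^{2m}}{m!}e^{m^2/\ell}\lesssim e^{\|Q\|_2^2}.
\]
For the last step, split the sum at $m=20\|Q\|_2^2$. As $\mathcal D(0)=\log(\ell!/\ell^\ell)+O(\log\ell)$, Jensen's inequality gives the upper bound.

For the lower bound, write the determinant as the product of the distances from each row to the span of the preceding rows. For row $i$ put $j=\ell-i+1$, and suppose $j\ge2$. Let $c$ be the $i$th column of the preceding rows, which is centered, and let $N$ be the matrix of their other columns. Given these rows, $\ell$ times the squared distance is a Gamma variable of shape $j$ plus an independent Poisson variable of mean
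\[
\lambda=\ell b_i^2/(1+Z),\qquad Z=c^*(NN^*)^{-1}c .
\]
The derivative in $\lambda$ of its expected logarithm is $\E(j+\mathrm{Poisson}(\lambda))^{-1}\ge(j+\lambda)^{-1}$. So row $i$ contributes at least $\E\log(1+\lambda/j)$ to $\mathcal D(Q)-\mathcal D(0)$.

The trace of $(NN^*)^{-1}$ is the sum of the inverse squared distances from each row of $N$ to the span of the others. Hence $\E Z\le(i-1)/(j-1)$. By convexity in $Z$, the contribution is at least $\log(1+b_i^2(1-1/j))$. The last row contributes a nonnegative amount, and summing over $i$ concludes.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\ell\to\infty$, and let $Q(\zeta)=\zeta Q_1+Q'(\zeta)$ be deterministic and analytic on disks exhausting $\C$, with $Q'(0)=0$. Suppose that $\|Q_1\|\to0$, $\|Q_1\|_2\to1$, and $\|Q'(\zeta)\|_2\to0$ locally uniformly. Then the zeros of $\det(\Xi+Q(\zeta))$ converge in distribution to the Ginibre process.
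\end{lemma}

\begin{proof}
Write $\Xi=\mathcal U\diag(s_i/\ell)\mathcal V^*$, with $s_1\le s_2\le\cdots$ and independent Haar unitaries $\mathcal U,\mathcal V$. Then
\[
\phi_\ell(\zeta):=\frac{\det(\Xi+Q(\zeta))}{\det\Xi}=\sum_{I\subset\{1,\dots,\ell\}}\Big(\prod_{i\in I}s_i^{-1}\Big)\det\big(\ell\,\mathcal U^*Q(\zeta)\mathcal V\big)_{I,I}.
\]
Given the $s_i$, the terms are orthogonal in $L^2$, because the phases of the columns of $\mathcal U$ are uniform. For $|I|=m$, the minor has second moment
\[
\ell^{2m}\binom\ell m^{-2}e_m(Q^*Q)\le\frac{m^{2m}\|Q(\zeta)\|_2^{2m}}{m!}.
\]
By \cite{Sza}, the event that $s_i\ge ci$ for all $i$ has probability tending to one as $c\downarrow0$, uniformly in $\ell$. Also $\sum_{|I|=m}\prod_{i\in I}i^{-2}\le\pi^{2m}/(2m+1)!$. On this event the second moments are thus dominated by a convergent series. So $\phi_\ell$ is tight as an analytic function, and the terms with $I\not\subset\{1,\dots,J\}$ are negligible as $J\to\infty$, uniformly in $\ell$.

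Fix $J$, and let $\mathcal V_J$ consist of the first $J$ columns of $\mathcal V$. The Gram matrix of $\sqrt\ell\,Q_1\mathcal V_J$ has mean $\|Q_1\|_2^2I_J$, and its entries have variance $O(\|Q_1\|^2\|Q_1\|_2^2)$. It therefore tends to $I_J$. Consequently the $J\times J$ corner of $\ell\,\mathcal U^*Q_1\mathcal V$ converges to a matrix of i.i.d.\ standard complex Gaussians. The corner of $\ell\,\mathcal U^*Q'(\zeta)\mathcal V$ tends to zero in $L^2$.

Along any subsequence on which $(1/s_i)_i$ converges in law, $\phi_\ell$ therefore converges to a random entire function whose law does not depend on $Q$. This function equals $1$ at $0$, so the zeros converge by Hurwitz's theorem. The choice $Q(\zeta)=-\zeta I/\sqrt\ell$ identifies the limit as the Ginibre process.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gauss}}

We first show that $\|Q_1\|_2\to1$ in probability. For a function $u$ of $\zeta$, let $\mathcal Au$ be its average on $|\zeta|=R$ minus $u(0)$. Take $\eta=R/n$. Theorem \ref{th:overlap}(3) and Green's formula give $R^{-2}\mathcal AU_\eta(z(\cdot))\to1$ in $L^1$.

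Let $u(\zeta)=\log|\det(\widehat Y-z(\zeta))|^2$. Since $\log(1+x)\le(1+\log(1+x))\,x/(1+x)$,
\[
0\le U_\eta(z(\zeta))-u(\zeta)\lesssim\big(1+\log_+\smin^{-1}(\widehat Y-z(\zeta))\big)\,\eta\tr\im G .
\]
By \eqref{crude} and Lemma \ref{lem:local}, the expectation of the right side is $O(R\log n)$. Thus $R^{-2}\E[\mathcal Au\mid\mathcal F]\to1$ in $L^1$.

On the event of Lemma \ref{lem:reduce}, the logarithm of the nonvanishing factor is harmonic and does not contribute to $\mathcal Au$. For small $\eps$, \eqref{Qbounds} shows that Lemma \ref{lem:logdet} applies on $|\zeta|\le R$, and that $\|Q(\zeta)-\zeta Q_1\|_2\to0$ uniformly there. Hence
\[
\E[\mathcal Au\mid\mathcal F]=\big(R\|Q_1\|_2+o(1)\big)^2+O(\log n),
\]
and $\|Q_1\|_2\to1$.

Given $\mathcal F$, the relative entropy of $\Xi+Q_0$ with respect to $\Xi$ is $\ell\|Q_0\|_2^2\lesssim1/\ell$. So we may drop $Q_0$ at a cost $o(1)$ in total variation. Lemma \ref{lem:limit}, applied conditionally on $\mathcal F$, finishes the proof. \qed

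\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Let $(Y,z_0)$ be a standard pair, and let $z(\zeta)=z_0+\zeta/\sqrt{\pi nf_n(z_0)}$. With the flow of Section \ref{sec:flow} and an independent Ginibre matrix $\Gamma$, put
\[
\widehat Y^\tau=Y^\tau+\sqrt{c_*\tau}\,\Gamma,\qquad0\le\tau\le\tau_*=n^{-1+b},\qquad b=\frac\delta{100L}.
\]
These matrices form standard pairs with $z_0$, and their densities at $z_0$ are $f_n(z_0)+o(1)$. Proposition \ref{prop:gauss} applies to $\widehat Y=\widehat Y^{\tau_*}$. It remains to compare $\widehat Y$ with $Y$. Let $\eta_0=n^{-1-\gamma}$, where $\gamma>0$ is small in terms of $b$.

\subsection{Comparison}

\begin{lemma}\label{lem:compare}
Let $\mathcal Z=\int U_\eta(z(\zeta))\,\nu(d\zeta,d\eta)$, where $\nu$ is a signed measure of bounded variation, carried by a fixed disk in $\zeta$ and by $\eta\in\{\eta_0,2\eta_0\}$. If $h$ and its first three derivatives are $O(n^{2\gamma})$, then
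\[
|\E h(\mathcal Z(Y))-\E h(\mathcal Z(\widehat Y))|\lesssim n^{-b}.
\]
\end{lemma}

\begin{proof}
Let $\eta_1=n^{-1+\gamma}$, and let $\Omega_z$ be $\Omega(\eta_1)$ for the pair $(\widehat Y^\tau,z)$. For $\eta\in\{\eta_0,2\eta_0\}$ we have $G(z,\eta)=\Omega_z\cO(n^{2\gamma})\Omega_z$, so all entries of $G$ are $O_\prec(n^{2\gamma})$. This persists when one entry of the matrix changes by $O_\prec(n^{-\delta})$. The derivatives of $U_\eta$ in a matrix entry are products of entries of $G$. Along $\widehat Y^\tau$, the term $c_*/n$ of \eqref{gen} is cancelled by $\Gamma$. Thus
\[
\frac d{d\tau}\E h(\mathcal Z)=-\sum_{i,j}V^\circ_{ij}\,\E\,\partial_{ij}\bar\partial_{ij}h(\mathcal Z)+O(n^{1-\delta+C\gamma}).
\]
The sum is an integral of terms of two kinds, with coefficients $O(n^{2\gamma})$:
\[
\sum_{i,j}V^\circ_{ij}\,g_i\,\gt_j\qquad\text{and}\qquad\sum_{i,j}V^\circ_{ij}\,G_{j'i}(z)\,G_{ij'}(z').
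\]

For $|z-z_0|\lesssim n^{-1/2}$ and $\eta'\ge\eta_1$, Theorem \ref{th:overlap}(2) shows that the resolvent expansion of $G(z,\eta')$ around $z_0$ converges. It gives $\im G(z,\eta')\lesssim\Omega_{z_0}^2$, and so $\Omega_z^2\lesssim\Omega_{z_0}^2\log n$ by \eqref{dyadic}. By Theorem \ref{th:overlap}(1), for $D$ balanced for $(Y,z_0)$,
\begin{equation}\label{microque}
\|\Omega_zD\Omega_{z'}\|_2\prec\theta n .
\end{equation}

For the first kind, $\|\gt\|_{\ell^2},\|g\|_{\ell^2}\prec n^{1/2+2\gamma}$. We also have $\|\Omega_z^{-2}\im G(z,\eta)\|_2^2\lesssim n^{4\gamma}\eta_1\tr\im G(z,\eta_1)\prec n^{5\gamma}$. Hence \eqref{microque} gives $\av{D\gt}\prec\theta n^{3\gamma}$. We apply \eqref{split} with $\alpha=\gt$ and $\lambda=\theta^{1/2L}$.

For the second kind, $G_{j'i}(z)G_{ij'}(z')=\tr(\beta_i\alpha_j)$, with $\alpha_j=\Omega_{z'}e_{j'}e_{j'}^*\Omega_z$ and $\|\beta_i\|_2\prec n^{4\gamma}$. Here $\|\alpha_j\|_2\prec1$, and \eqref{microque} gives $\|n^{-1}\sum_jD_j\alpha_j\|_2\prec\theta$. We again apply \eqref{split} with $\lambda=\theta^{1/2L}$.

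Both kinds are therefore $O_\prec(n^{1+C\gamma}\theta^{1/2L})$. Integrating over $\tau$ gives the bound $n^{b+C\gamma-\delta/40L}\le n^{-b}$.
\end{proof}

\subsection{Removing the regularization}

Let $B_R$ be the centered disk of radius $R$.

\begin{lemma}\label{lem:potential}
Let $u_n,u_n'$ be random subharmonic functions on $\C$. Suppose there is $c>0$ such that, for each fixed $R$:
\begin{enumerate}[label=(\alph*)]
\item $I(R):=\|u_n-u_n'\|_{L^1(B_R)}\le n^2$ with probability tending to one;
\item $\PP(|u_n(\zeta)-u_n'(\zeta)|>n^{-c})\lesssim n^{-c}$ uniformly in $\zeta\in B_R$;
\item the masses $\Delta u_n(B_R)$ are tight.
\end{enumerate}
Then $I(R)\to0$ in probability for each $R$.
\end{lemma}

\begin{proof}
Testing against a cutoff function gives $\Delta u_n'(B_{R+1})\lesssim\Delta u_n(B_{R+2})+I(R+2)$. On $B_{R+1}$, write $u_n-u_n'$ as a logarithmic potential plus a harmonic function. This gives
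\[
\|u_n-u_n'\|_{L^2(B_R)}\lesssim\Delta u_n(B_{R+2})+I(R+2).
\]
By (b), with probability tending to one, the subset of $B_R$ where $|u_n-u_n'|>n^{-c}$ has area at most $n^{-c/2}$. By Cauchy--Schwarz,
\[
I(R)\lesssim n^{-c}+n^{-c/4}\big(\Delta u_n(B_{R+2})+I(R+2)\big).
\]
Iterate this $\lceil12/c\rceil$ times and use (a) and (c).
\end{proof}

\subsection{Conclusion}

For either $Y$ or $\widehat Y$, let $u(\zeta)$ be $\log|\det|^2$ of the matrix shifted by $z(\zeta)$, and let $u'(\zeta)=U_{\eta_0}(z(\zeta))$. Both are subharmonic, $u\le u'$, and $\Delta u/4\pi$ is the rescaled eigenvalue process. Condition (a) holds because $u'\lesssim n\log n$ w.o.p., while $u=\sum_i\log|\lambda_i-z(\zeta)|^2$ has integral at least $-Cn\log n$ on $B_R$.

We check (b). Let $\sigma_i$ be the singular values at $z(\zeta)$, and put
\[
\mathcal Z=U_{2\eta_0}-U_{\eta_0}=\sum_i\log\Big(1+\frac{3\eta_0^2}{\sigma_i^2+\eta_0^2}\Big).
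\]
If $\mathcal Z\le1/10$, then $\sigma_i\ge\eta_0$ for all $i$, and $u'-u=\sum_i\log(1+\eta_0^2/\sigma_i^2)\lesssim\mathcal Z$.

For $\widehat Y$, Lemma \ref{lem:smin} gives $\smin\ge n^{-1-\gamma/4}$ outside an event of probability $O(n^{-\gamma/5})$. Then Lemma \ref{lem:local} and \eqref{dyadic} give $\mathcal Z\le3\eta_0^2\sum_i\sigma_i^{-2}\prec n^{-3\gamma/2}$. Apply Lemma \ref{lem:compare} to a smooth $h$ that increases from $0$ to $1$ on $[n^{-\gamma/2},2n^{-\gamma/2}]$. It shows that $\PP(\mathcal Z>2n^{-\gamma/2})\lesssim n^{-\gamma/5}$ for $Y$ too. So (b) holds for both matrices.

For $\widehat Y$, the measure $\Delta u/4\pi$ converges to the Ginibre process by Proposition \ref{prop:gauss}. By Lemma \ref{lem:potential}, so does $\Delta u'/4\pi$. For each $\phi\in C_c^\infty(\C)$, Lemma \ref{lem:compare} shows that $\int u'\,\Delta\phi$ has the same limit law for $Y$ as for $\widehat Y$. Hence $\Delta u'/4\pi$ converges to the Ginibre process for $Y$ as well, and in particular its masses are tight. Lemma \ref{lem:potential}, with the roles of $u$ and $u'$ exchanged, gives the same limit for $\Delta u/4\pi$. Together with Lemma \ref{lem:ME}(4), this proves Theorem \ref{th:main}. \qed

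\end{document}
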